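\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=0.4ex,topsep=0.6ex}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
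\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\free}{\operatornamewithlimits{\text{\Large$\ast$}}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Superrigidity for von Neumann equivalence\\[0.5ex] and W$^*$-correlations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every countable group embeds into an icc property~(T) group $W$ that is superrigid for von Neumann equivalence: any countable group that is von Neumann equivalent to $W$ is virtually isomorphic to $W$. We also determine all separable II$_1$ factors that are W$^*$-correlated to $L(W)$. They are the amplifications of the twisted group factors of the finite index subgroups of $W$. There are continuum many pairwise inequivalent groups of this kind. A variant of the construction shows that every countable Borel equivalence relation reduces to von Neumann equivalence of property~(T) groups.
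\end{abstract}

\section{Introduction and main results}

Measure equivalence \cite{Gro91} and W$^*$-equivalence compare two countable groups through their measure preserving actions, resp.\ through their group von Neumann algebras. Ishan, Peterson and Ruth \cite{IPR19} replaced the measure space in Gromov's definition by a semifinite von Neumann algebra. The resulting relation, \emph{von Neumann equivalence}, is implied by both of the others. It only depends on the group von Neumann algebras, and its counterpart for arbitrary finite von Neumann algebras is the relation of being \emph{W$^*$-correlated} \cite{BV22,DV25}.

Drimbe and Vaes \cite[Theorem~A]{DV25} found the first uncountable family of groups that are pairwise not von Neumann equivalent. These are free products of direct powers of $\F_2$, and all but countably many of them are infinitely generated. For measure equivalence, more is known. Ioana and Tucker-Drob \cite{ITD25} and, independently, Fournier-Facio and Sun (see the introduction of \cite{ITD25}) constructed continuum many inequivalent property~(T) groups. The first proof works with measurable cocycles. The second uses the proportionality of $\ell^2$-Betti numbers, which fails for von Neumann equivalence since $L(\F_2)\cong L(\F_\infty)$ by \cite{OAI26a}.

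These results separate the members of a family from each other. The strongest form of rigidity is to determine the entire equivalence class of a group. Our first main result does this for continuum many property~(T) groups, with an arbitrary prescribed subgroup.

\begin{letterthm}[{See Theorem \ref{thm.superrigid}}]\label{thm.A}
Every countable group $C$ embeds into an icc group $W$ with property~(T) such that, for every countable group $H$, the following are equivalent.
\begin{enumerate}
\item $L(H)$ is W$^*$-correlated to $L(W)$.
\item $H$ is von Neumann equivalent to $W$.
\item $H$ is measure equivalent to $W$.
\item There is a homomorphism $H\to W$ with finite kernel and finite index image.
\end{enumerate}
Moreover, $L(H)\cong L(W)^t$ implies that $t=1$ and $H\cong W$.

For every $C$, there are continuum many such groups $W$ that are pairwise not von Neumann equivalent. They can be taken torsion free if $C$ is torsion free.
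\end{letterthm}

Superrigidity for measure equivalence is known, for instance, for mapping class groups \cite{Kid10} and for $\operatorname{Out}(\F_n)$, $n\geq 3$ \cite{GH21}. The first W$^*$-superrigid groups were found in \cite{IPV10}, and the first ones with property~(T) in \cite{CIOS21}. To our knowledge, Theorem \ref{thm.A} provides the first infinite groups that are superrigid for von Neumann equivalence.

A W$^*$-correlation may also connect $L(W)$ to an algebra that does not come with a group. Passing to finite index subgroups, twisting by scalar $2$-cocycles, amplifying and taking direct sums all preserve the W$^*$-correlation class. Our second main result says that nothing else can happen.

\begin{letterthm}[{See Theorem \ref{thm.class}}]\label{thm.B}
Let $W$ be any of the groups constructed for Theorem \ref{thm.A}. A finite von Neumann algebra with separable predual is W$^*$-correlated to $L(W)$ if and only if it is a finite or countable direct sum of factors $L_\om(W_0)^t$, where $W_0<W$ has finite index, $\om\in Z^2(W_0,\T)$ and $t>0$.
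\end{letterthm}

The closest earlier results concern bifinite bimodules, i.e.\ W$^*$-correlations with trivial auxiliary algebra, between two twisted group factors. See \cite{DoV24} for left-right wreath products and \cite{OAI26b} for property~(T) lattices. In Theorem \ref{thm.B}, both the auxiliary algebra and the second algebra are arbitrary. Using the recent existence of torsion free hyperbolic groups that are not residually finite, one can even arrange that $W$ has no proper subgroups of finite index, see Remark \ref{rem.no-finite-quotients}.

Finally, we prove the following result on the complexity of the classification problem. For measure equivalence and for isomorphism, it is due to Ioana and Tucker-Drob \cite[Theorem 1.2]{ITD25}.

\begin{letterthm}[{See Theorem \ref{thm.Borel}}]\label{thm.C}
Every countable Borel equivalence relation is Borel reducible to von Neumann equivalence on the space of marked, torsion free, icc groups with property~(T).
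\end{letterthm}

Our groups are variants of the wreath-like products of \cite{CIOS21,CIOS23}. In Theorem \ref{thm.A}, the group $W$ is an extension of a hyperbolic group $\Gamma$ by a subgroup $N$ of $\bigoplus_e (A\ast A)$. The sum runs over the edges of a Cayley graph of $\Gamma$ whose only automorphisms are the translations. Two coordinates of $N$ are independent unless the edges meet, in which case they share a quotient $A$. So $N$ remembers the graph.

In Section \ref{sec.rigidity}, we show that every self-correlation of $L(W)$ respects $N$, its coordinates and their adjacency. It is therefore trivial on $\Gamma$. Property~(T) then forces it to be trivial on $W$, by a lifting result proven in Section \ref{sec.lifting}. The last two sections apply to any icc group with only trivial self-correlations. Section \ref{sec.superrigid} is a noncommutative version of Furman's argument in \cite{Fur99}. In Section \ref{sec.class}, we recover a crossed product decomposition of any correlated algebra.

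\section{Preliminaries}

All groups are countable. All von Neumann algebras have separable predual, and all traces are normal, faithful and semifinite.

\subsection{Proper actions and couplings}

Let $\si$ be a trace preserving action of a group $\Sigma$ on $(M,\Tr)$. We call $y\in M^+$ a \emph{cutoff} if $\sum_{s\in\Sigma}\si_s(y)=1$, and we call the action \emph{proper} if a cutoff exists. Then $\Tr_\Sigma(x)=\Tr(y^{1/2}xy^{1/2})$ is a trace on the fixed point algebra $M^\Sigma$. Exchanging the order of summation, one gets
\begin{equation}\label{eq.sum}
\Tr_\Sigma\Bigl(\sum_{s\in\Sigma}\si_s(a)\Bigr)=\Tr(a)\quad\text{for all $a\in M^+$,}
\end{equation}
where the sum lies in the extended positive cone. It follows that $\Tr_\Sigma$ does not depend on $y$, that every cutoff has trace $\Tr_\Sigma(1)$, and that $\Tr_\Sigma$ is preserved by the trace preserving automorphisms normalizing the action.

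Every subgroup $\Sigma_0<\Sigma$ acts properly as well. For $a\in L^1(M^{\Sigma_0})^+$, the restriction of $\Tr_{\Sigma_0}(a\,\cdot\,)$ to $M^\Sigma$ has density $\sum_{s\in\Sigma/\Sigma_0}\si_s(a)$. If $\Sigma_0$ is normal, $\Sigma/\Sigma_0$ acts properly on $M^{\Sigma_0}$.

We use two further consequences of properness.
\begin{itemize}[itemsep=0.3ex]
\item The map $\xi\mapsto(\si_s(y)^{1/2}\xi)_s$ embeds $L^2(M)$ into a multiple of the regular representation. So the coefficients of $\Sigma$ on $L^2(M)$ \emph{vanish at infinity}.
\item The map $\ell^\infty(\Sigma)\to M:\varphi\mapsto\sum_s\varphi(s)\si_s(y)$ is unital, positive and equivariant. So if $M$ has a $\Sigma$-invariant state, normal or not, then $\Sigma$ is \emph{amenable}.
\end{itemize}

\begin{definition}
A \emph{coupling} of groups $G_1$ and $G_2$ is a nonzero $(M,\Tr)$ with commuting representations $u:G_1\to\cU(M)$ and $v:G_2\to\cU(M)$ such that $\Ad u$ and $\Ad v$ both have a cutoff of finite trace. We write $\si_{(g,h)}=\Ad(u_gv_h)$ and view $G_1$, $G_2$ as subgroups of $G_1\times G_2$.

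An icc group $W$ is \emph{taut} if every coupling of $W$ with itself contains a projection $q$ such that $\si_{(g,g)}(q)=q$ for all $g\in W$ and $\sum_{g\in W}\si_{(g,1)}(q)=1$.
\end{definition}

Couplings are the von Neumann couplings of \cite{IPR19}, with cutoffs in place of fundamental domains. This makes them stable under cutting by nonzero invariant projections. The word ``taut'' is borrowed from \cite{BFS13}. Note that $q$ has finite trace, because it is a cutoff. The projections $q_k=\si_{(k,1)}(q)$ satisfy $\si_{(g,h)}(q_k)=q_{gkh^{-1}}$.

Following \cite[Definition 4.1]{DV25}, finite von Neumann algebras $A$ and $B$ are \emph{W$^*$-correlated} if there are a finite von Neumann algebra $P$ and an $A$-$(P\ovt B)$-bimodule $\cH$ with the following properties: $A$ and $B$ act faithfully, $\cH$ embeds into a finite multiple of the standard right $(P\ovt B)$-module, and the actions of $A$ and $P$ define a left $(P\op\ovt A)$-module that embeds into a finite multiple of the standard one. By \cite[Proposition 4.6]{DV25}, we may take $P$ and $\cH$ separable. Von Neumann equivalent groups have W$^*$-correlated von Neumann algebras, by \cite[Theorem 1.5]{IPR19} and \cite[Proposition 4.8]{DV25}.

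\begin{lemma}\label{lem.coupling}
Let $(P,\tau)$ be tracial and let $\cH$ be a nonzero Hilbert $P$-module. Let $M$ be the commutant of $P$, with its canonical trace, and let $u$, $v$ be commuting representations of $G_1$, $G_2$ in $\cU(M)$. Assume that for $i=1,2$, there is a $P$-linear $G_i$-equivariant isometry of $\cH$ into a finite multiple of $L^2(P)\ot\ell^2(G_i)$. Then $M$ is a coupling.

In particular, $G_1$ and $G_2$ admit a coupling if $L(G_1)$ and $L(G_2)$ are W$^*$-correlated.
\end{lemma}
\begin{proof}
Compress to $\cH$ the projection onto the finitely many copies of $L^2(P)\ot\delta_1$. This gives a cutoff of finite trace.
\end{proof}

\subsection{Intertwining-by-bimodules in a coupling}

For subalgebras $Q\subset p\cM p$ and $B\subset\cM$ of a tracial von Neumann algebra, Popa's relation $Q\prec B$ \cite{Pop03} means that $Q$ commutes with a nonzero projection of finite trace in $p\langle\cM,e_B\rangle p$. We translate this to couplings.

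Fix a coupling $M$ and subgroups $\Sigma_i<G_i$. Define
$$z(\Sigma_1,\Sigma_2)=\bigvee\{f\in M^{\Sigma_1\times\Sigma_2}\mid f\text{ is a projection and }\Tr_{\Sigma_2}(f)<\infty\}\;,$$
and define $z(\Sigma_2,\Sigma_1)$ in the same way using $\Tr_{\Sigma_1}$. The projection $z(\Sigma_1,\Sigma_2)$ commutes with $M^{\Sigma_1\times\Sigma_2}$, and
$$\si_{(g,h)}(z(\Sigma_1,\Sigma_2))=z(g\Sigma_1g^{-1},h\Sigma_2h^{-1})\;.$$
Taking spectral projections, we see that it dominates the support of every $\Sigma_1$-invariant positive element of $L^1(M^{\Sigma_2})$ or $L^2(M^{\Sigma_2})$. In particular, if $r\in M^{\Sigma_1\times\Sigma_2}$ is a projection with $r\,z(\Sigma_1,\Sigma_2)\neq0$, then $r$ dominates a nonzero projection $f$ as in the definition.

\begin{lemma}\label{lem.picture}
Let $f_0\in M^{\Sigma_1\times\Sigma_2}$ be a nonzero projection with $\Tr_{\Sigma_2}(f_0)<\infty$. There are a nonzero projection $f\leq f_0$ in $M^{\Sigma_1\times\Sigma_2}$, a tracial $P$, a projection $p\in P\ovt L(\Sigma_2)$ and an isomorphism
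$$\Phi:fMf\to p\bigl(P\ovt B(\ell^2(\Sigma_2))\bigr)p$$
such that $\pi(g)=\Phi(u_gf)$ is a representation of $\Sigma_1$ in $p(P\ovt L(\Sigma_2))p$, and for all $\Sigma_i'<\Sigma_i$,
$$\pi(\Sigma_1')''\prec P\ovt L(\Sigma_2')\quad\text{if and only if}\quad f\,z(\Sigma_1',\Sigma_2')\neq0\;.$$
\end{lemma}
\begin{proof}
Let $y$ be a cutoff for $\Sigma_2$ and let $\rho$ be the right regular representation. The column $V=\sum_{s\in\Sigma_2}y^{1/2}v_s\ot\delta_s$ is an isometry with $Vv_s=(1\ot\rho_s)V$. So $\Ad V$ identifies $M$ with a corner of $M\ovt B(\ell^2(\Sigma_2))$, and maps $f_0$ to a projection of finite trace in $M\ovt L(\Sigma_2)$.

Choose a projection $r\in M$ of finite trace such that $r\ot1$ is not orthogonal to $Vf_0V^*$. By comparison of finite projections, a nonzero central cut of $Vf_0V^*$ is equivalent, in matrices over $M\ovt L(\Sigma_2)$, to a projection $p\in M_k(rMr)\ovt L(\Sigma_2)$. This cut corresponds to $f=f_0c$ with $c$ central in $M^{\Sigma_2}$. Since $u(G_1)\subset M^{\Sigma_2}$, the projection $f$ is $\Sigma_1$-invariant.

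Put $P=M_k(rMr)$ and define $\Phi$ by composing $\Ad V$ with this equivalence. Then $\Phi$ carries $\Ad v_s$ to $\Ad(1\ot\rho_s)$ and scales the trace. It thus maps $fM^{\Sigma_2'}f$ onto $p\langle P\ovt L(\Sigma_2),e_{P\ovt L(\Sigma_2')}\rangle p$, and $\Tr_{\Sigma_2'}$ to a multiple of the canonical trace. The conclusion follows.
\end{proof}

The next lemma, and its use in Section \ref{sec.rigidity}, are modeled on \cite[Lemmas 4.14 and 4.15]{DV25}. It also holds with $G_1$ and $G_2$ exchanged.

\begin{lemma}\label{lem.z}
Let $\Sigma_i,\Sigma_i'<G_i$.
\begin{enumerate}
\item If $\Sigma_2<\Sigma_2'$, then $z(\Sigma_1,\Sigma_2)\leq z(\Sigma_1,\Sigma_2')$.
\item If $z(\Sigma_1,\Sigma_2)\,z(\Sigma_2,\Sigma_1')\neq0$, then $\Sigma_1\cap\Sigma_1'$ has finite index in $\Sigma_1$.
\item If $\Sigma_1$ and $\Sigma_1'$ normalize each other, then $z(\Sigma_1,\Sigma_2)\,z(\Sigma_1',\Sigma_2)\leq z(\Sigma_1\Sigma_1',\Sigma_2)$.
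\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $f$ as in the definition of $z(\Sigma_1,\Sigma_2)$, the element $\sum_{s\in\Sigma_2'/\Sigma_2}\si_s(f)$ of $L^1(M^{\Sigma_2'})$ is $\Sigma_1$-invariant and its support dominates $f$.

(ii) Take projections $f\in M^{\Sigma_1\times\Sigma_2}$ and $f'\in M^{\Sigma_1'\times\Sigma_2}$ with $\Tr_{\Sigma_2}(f)<\infty$, $\Tr_{\Sigma_1'}(f')<\infty$ and $ff'\neq0$. The element $a=\sum_{g\in G_1/\Sigma_1'}\si_g(f')$ of $L^1(M^{G_1})$ is $\Sigma_2$-invariant. Put $c=1_{[0,k]}(a)$ and $b=cf'c$, with $k$ so large that $fbf\neq0$. Then $b\in M^{\Sigma_1'\times\Sigma_2}$ and $\sum_{g\in G_1/\Sigma_1'}\si_g(b)\leq k$. Therefore,
$$[\Sigma_1:\Sigma_1\cap\Sigma_1']\,\Tr_{\Sigma_2}(fbf)=\sum_{g\in\Sigma_1/(\Sigma_1\cap\Sigma_1')}\Tr_{\Sigma_2}(f\si_g(b)f)\leq k\Tr_{\Sigma_2}(f)<\infty\;.$$

(iii) All three projections lie in the center of $M^{\Sigma_1\Sigma_1'\times\Sigma_2}$. Assume that
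$$c=z(\Sigma_1,\Sigma_2)\,z(\Sigma_1',\Sigma_2)\,(1-z(\Sigma_1\Sigma_1',\Sigma_2))$$
is nonzero. Take a nonzero projection $f'\leq c$ in $M^{\Sigma_1'\times\Sigma_2}$ with $\Tr_{\Sigma_2}(f')<\infty$. Let $\xi$ be the orthogonal projection of $f'$ onto the $\Sigma_1$-invariant vectors of $L^2(M^{\Sigma_2})$. Since $f'\leq z(\Sigma_1,\Sigma_2)$, we have $\xi\neq0$. Also, $\xi$ is positive, is supported under $c$, and is $\Sigma_1'$-invariant because $\Sigma_1'$ normalizes $\Sigma_1$. This contradicts $c\perp z(\Sigma_1\Sigma_1',\Sigma_2)$.
\end{proof}

\subsection{Relative amenability}

Recall from \cite{OP07} that $Q\subset p\cM p$ is \emph{amenable relative to} $B\subset\cM$ if $p\langle\cM,e_B\rangle p$ has a $Q$-central positive functional that restricts to the trace on $p\cM p$. We collect the known results that we need.

\begin{proposition}\label{prop.known}
Let $\cM$ and $P$ be tracial, and let $Q\subset p\cM p$ and $B\subset\cM$ be von Neumann subalgebras.
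\begin{enumerate}
\item (\cite[Lemmas 2.6 and 2.7]{DHI16}) There is a largest projection $q\in Q'\cap p\cM p$ such that $Qq$ is amenable relative to $B$. It commutes with the normalizer of $Q$, and it is nonzero if $Q\prec B$. Amenability relative to $B$ passes to increasing unions.
\item (\cite[Theorem 2.1]{OP07} and property~(T)) If $Q$ is generated by a unitary representation of a property~(T) group and is amenable relative to $B$, then $Q\prec B$.
\item (\cite[Theorem 1.4]{PV12}, see also \cite[Section 3]{DV25}) Let $\cM=P\ovt L(\Gamma)$ with $\Gamma$ hyperbolic, and assume that $Q\not\prec P\ot1$. Then $Q'\cap p\cM p$ is amenable relative to $P\ot 1$. If $Q$ is amenable relative to $P\ot1$, then so is the algebra generated by its normalizer.
\item (\cite[Theorem 6.4]{Ioa12}) Let $\cM=\cM_1\ast_B\cM_2$. Then $Q'\cap p\cM p\prec B$, or $\mathcal N_{p\cM p}(Q)''\prec\cM_i$ for some $i$, or $Qq$ is amenable relative to $B$ for a nonzero projection $q\in Q'\cap p\cM p$.
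\item (\cite[Proposition 2.7]{PV11}) Let $B_1,B_2\subset\cM$ form a commuting square, with $B_1$ regular. If $Q$ is amenable relative to $B_1$ and to $B_2$, it is amenable relative to $B_1\cap B_2$.
\item (\cite[Corollary 2.7]{DV25}) Let $\cM=P\ovt D$ and let $B_i,D_i\subset D$ be nets of subalgebras such that $(D_i)$ is increasing with dense union and $L^2(D)$ is a coarse $B_i$-$D_i$-bimodule for every $i$. If $Q$ is amenable relative to every $P\ovt B_i$, it is amenable relative to $P\ot1$.
\end{enumerate}
\end{proposition}

\section{A family of property (T) groups}\label{sec.groups}

Fix a torsion free hyperbolic group $G$ and a nontrivial normal subgroup $\Lambda\lhd G$ with property~(T). The main case is $\Lambda=G$, for instance a torsion free uniform lattice in $\operatorname{Sp}(2,1)$. As in \cite{ITD25}, it is useful to allow $\Lambda\neq G$, but we only do so for Theorem \ref{thm.C}.

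The following lemma is a case of \cite[Proposition 4.21]{CIOS23}. We include a short proof.

\begin{lemma}\label{lem.CL}
There is a free subgroup $F<\Lambda$ of rank two, with normal closure $N_0$ in $G$, such that $\Gamma=G/N_0$ is torsion free, nonelementary and hyperbolic, and $N_0=\free_{s\in\Gamma}t_sFt_s^{-1}$ for suitable lifts $t_s\in G$ of the elements $s\in\Gamma$.
\end{lemma}
\begin{proof}
By \cite{Kap99}, $\Lambda$ contains a free group $F'=\langle a,b,c,d\rangle$ of rank four that is malnormal and quasiconvex in $G$. So $G$ is hyperbolic relative to $F'$. By the Dehn filling theorems of \cite{Osi07,Sun20}, there is a finite subset of $F'\setminus\{1\}$ such that the following holds for every $K\lhd F'$ avoiding it. Writing $N_0$ for the normal closure of $K$ in $G$, the group $F'/K$ embeds into $G/N_0$, the group $G/N_0$ is hyperbolic relative to $F'/K$, and $N_0=\free_{t\in T}tKt^{-1}$ for a left transversal $T$ of $F'N_0$ in $G$.

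Choose a retraction $r:F'\to\langle a,b\rangle$ whose kernel $K$ avoids this finite set. Put $F=\langle c\,r(c)^{-1},d\,r(d)^{-1}\rangle$. Then $F'=F\ast\langle a,b\rangle$, so that $K=\free_{t\in\langle a,b\rangle}tFt^{-1}$. This gives the decomposition of $N_0$. Since $F'/K\cong\F_2$, the group $\Gamma$ is nonelementary hyperbolic.

Finally, $N_0$ is free and its abelianization is a free $\Z\Gamma$-module. If $Z<\Gamma$ had prime order, with preimage $G_Z<G$, the Hochschild-Serre spectral sequence would give $H^n(G_Z,\Z)\cong H^n(Z,\Z)$ for all $n\geq3$. This is impossible because $G$ has finite cohomological dimension.
\end{proof}

We write $g\mapsto\bar g$ for the quotient map to $\Gamma$. The group $\Lambda/N_0$ is infinite, since an infinite virtually free group does not have property~(T).

By \cite[Theorem 1.1]{LS22}, every finitely generated group that is not virtually abelian has a locally finite Cayley graph whose only automorphisms are the left translations. Fix such a graph for $\Gamma$. Its edges are two-element subsets of $\Gamma$, and we denote the edge set by $E$. Note that $\Gamma$ acts freely on $E$.

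A \emph{labeling} is a family $L=(L_s)_{s\in\Gamma}$ of infinite index normal subgroups of $F$ such that $L_{\bar gs}=L_s$ for all $g\in\Lambda$. The group $\Gamma$ acts on labelings by $(\gamma\cdot L)_s=L_{\gamma^{-1}s}$. When $\Lambda=G$, a labeling is a single normal subgroup of $F$ and this action is trivial.

Put $A_s=F/L_s$. For $U\subset\Gamma$, let $K^L_U$ be the kernel of the natural map $N_0\to\free_{s\in U}A_s$. It is the normal closure in $N_0$ of all the groups $t_sL_st_s^{-1}$ and of the groups $t_sFt_s^{-1}$ with $s\notin U$. Since $gt_s\in N_0t_{\bar gs}$, we have
\begin{equation}\label{eq.K}
gK^L_Ug^{-1}=K^{\bar g\cdot L}_{\bar gU}\quad\text{for all $g\in G$,}\qquad\text{and}\qquad K^L_UK^L_{U'}=K^L_{U\cap U'}\;.
\end{equation}
So $K^L=\bigcap_{e\in E}K^L_e$ is a normal subgroup of $\Lambda$, and we define
$$W_L=\Lambda/K^L\qquad\text{and}\qquad N=N_0/K^L\;.$$

For an edge $e=\{s,t\}$, write $D_e=A_s\ast A_t$ and let $N^e$ be the kernel of the surjection $\theta_e:N\to D_e$. An element of $N_0$ involves only finitely many vertices, so the maps $\theta_e$ embed $N$ into $\bigoplus_{e\in E}D_e$. For finite $S\subset E$, let $N_S$ be the subgroup of elements of $N$ supported in $S$. The groups $N^e$ and $N_S$ are normal in $N$. For $g\in W_L$, we have $gN^eg^{-1}=N^{\bar ge}$ and $gN_Sg^{-1}=N_{\bar gS}$. Put $R_e=N_{\{e\}}$.

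\begin{proposition}\label{prop.groups}
Let $L$ be a labeling.
\begin{enumerate}
\item Each $R_e$ is a nonabelian free group that commutes with $N^e$. For $d\neq e$, the group $N^d\cap N^e$ has infinite index in $N^e$.
\item With $R=\bigoplus_{e\in E}R_e$, we have $N/R=\bigoplus_{s\in\Gamma}A_s$. Conjugation by $g\in\Lambda$ permutes the summands of $R$ and of $N/R$ according to $\bar g$.
\item Let $S\subset E$ be finite and nonempty. The product $\prod_{e\in S}N^e$ has infinite index in $N$ if the edges of $S$ have a common vertex, and equals $N$ otherwise.
\item The group $W_L$ is icc, has property~(T) and contains every $A_s$. It is torsion free if all $A_s$ are.
\item We have $W_{\gamma\cdot L}\cong W_L$ for all $\gamma\in\Gamma$. If $K^L=K^{L'}$, then $L=L'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $e=\{s,t\}$. Every other edge misses $s$ or $t$. So the commutators of $t_sFt_s^{-1}$ with $t_tFt_t^{-1}$ give elements of $R_e$, and $\theta_e(R_e)$ contains the kernel of $D_e\to A_s\times A_t$. The converse inclusion holds because $s$ and $t$ also lie on other edges. This kernel is a nonabelian free group. For $d\neq e$, we have $R_d\subset N^e$ and $R_d\cap N^d=\{1\}$. This proves (i).

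An element $n\in N$ lies in the kernel of the surjection $N\to\bigoplus_sA_s$ if and only if $\theta_e(n)\in\theta_e(R_e)$ for all $e$. This proves (ii). By \eqref{eq.K}, the quotient of $N$ by the product in (iii) is the free product of the $A_s$ with $s\in\bigcap_{e\in S}e$. This proves (iii).

Since $K^L\cap t_sFt_s^{-1}=t_sL_st_s^{-1}$, the group $A_s$ embeds into $W_L$, and $K^L$ determines $L$. Together with \eqref{eq.K}, we get (v). Property~(T) is inherited from $\Lambda$. If all $A_s$ are torsion free, so are $N$ and $W_L/N<\Gamma$, and hence $W_L$.

Let $g\in W_L$ have a finite conjugacy class. Then $g$ commutes with a nontrivial element of $R_e$. So $\bar ge=e$ and $g\in N$. All $D_e$ are icc quotients of $N$, so that $\theta_e(g)=1$ for all $e$, and $g=1$.
\end{proof}

\section{Lifting invariant states}\label{sec.lifting}

The following result is in the spirit of Popa's cocycle superrigidity theorem \cite{Pop05} and of the rigidity theorems for wreath products in \cite{Ioa06,IPV10}. In place of a malleable deformation, we use a random partition of the index set.

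\begin{proposition}\label{prop.lifting}
Let a property~(T) group $\Lambda$ act by automorphisms on $C=\bigoplus_{i\in I}C_i$. Assume that $g(C_i)=C_{gi}$ for an action $\Lambda\curvearrowright I$ with infinite orbits. Let $\si$ be a trace preserving action of $C\rtimes\Lambda$ on $(M,\Tr)$ whose restriction to $C$ is proper.

If $M^C$ has a $\Lambda$-invariant normal state, then so does $M$.
\end{proposition}
\begin{proof}
For $J\subset I$, write $C_J=\bigoplus_{i\in J}C_i$ and $M_J=M^{C_{I\setminus J}}$. So $M_\emptyset=M^C$, $M_I=M$ and $\si_g(M_J)=M_{gJ}$ for $g\in\Lambda$. Let $X$ be the space of subsets of $I$, and let $\mu_m$ be the law of the random subset that contains each $i$ independently with probability $1/m$. Define the von Neumann algebra
$$\cM_m=\{x\in L^\infty(X,\mu_m)\ovt M\mid x(J)\in M_J\text{ for a.e.\ }J\}\;,$$
on which $\Lambda$ acts by $(g\cdot x)(J)=\si_g(x(g^{-1}J))$.

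{\bf Step 1.} We prove that $\cM_m$ has a $\Lambda$-invariant normal state when $m$ is large.

Extend the given state to a normal state $\psi$ on $M$, and put $\psi_m(x)=\int\psi(x(J))\,d\mu_m(J)$. Fix $g\in\Lambda$ and $\eps>0$. The functional $\psi\circ\si_g-\psi$ vanishes on $M^C$. By the Hahn-Banach theorem, it lies within $\eps$ of a finite sum $\sum_k(\eta_k\circ\si_{s_k}-\eta_k)$ with $\eta_k\in M_*$ and $s_k\in C$. Take a finite $S\subset I$ with all $s_k\in C_S$. The sum vanishes on $M_J$ whenever $J\cap S=\emptyset$. Hence,
$$\|\psi_m\circ g-\psi_m\|\leq\eps+2|S|/m\;.$$
So the states $\psi_m$ are almost invariant. By the Powers-St{\o}rmer inequality and property~(T), the standard Hilbert space of $\cM_m$ contains an invariant unit vector for large $m$. This concludes Step~1, and we fix such an $m$.

{\bf Step 2.} We construct a nonzero $\Lambda$-invariant projection $z\in M^C$ with $\Tr_C(z)<\infty$, and a measurable field $S(J)\in M_J^+$, such that almost everywhere,
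\begin{equation}\label{eq.S}
S(gJ)=\si_g(S(J))\quad\text{for $g\in\Lambda$,}\qquad\text{and}\qquad\sum_{s\in C_J}\si_s(S(J))=z\;.
\end{equation}

Extend the invariant state to a normal state on $L^\infty(X,\mu_m)\ovt M$, with density $D:X\to L^1(M)^+$. The restriction of $\Tr(D(J)\,\cdot\,)$ to $M_J$ has density $T(J)=\sum_{s\in C_{I\setminus J}}\si_s(D(J))$. Invariance of the state means that $T(gJ)=\si_g(T(J))$ a.e. So
$$a(J)=\sum_{s\in C_J}\si_s(T(J))=\sum_{s\in C}\si_s(D(J))$$
is an equivariant measurable map from $X$ to $L^1(M^C)$.

Since $\Lambda\curvearrowright I$ has infinite orbits, $\Lambda$ acts ergodically on $X\times X$. The invariant function $\|a(J)-a(J')\|_1$ is thus a.e.\ constant, and the constant is zero because $L^1(M^C)$ is separable. So $a(J)$ is a.e.\ equal to a nonzero $\Lambda$-invariant element $a$. Choose $\delta>0$ with $z=1_{[\delta,1/\delta]}(a)\neq0$. Put $b=a^{-1/2}z$ and $S(J)=bT(J)b$. Then \eqref{eq.S} holds. In particular, $0\leq S(J)\leq z$.

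{\bf End of the proof.} Color the elements of $I$ independently and uniformly with $m$ colors. The color classes $J_1,\ldots,J_m$ each have law $\mu_m$, and $C=C_{J_1}\times\cdots\times C_{J_m}$. Write $S_k=S(J_k)$ and
$$Y=S_1^{1/2}\cdots S_{m-1}^{1/2}\,S_m\,S_{m-1}^{1/2}\cdots S_1^{1/2}\;.$$
The element $S_k$ is fixed by $C_{J_l}$ for all $l\neq k$. Summing first over $C_{J_m}$, then over $C_{J_{m-1}}$, and so on, we get from \eqref{eq.S} that $\sum_{s\in C}\si_s(Y)=z$. By \eqref{eq.sum}, $\Tr(Y)=\Tr_C(z)$. Since $Y$ depends equivariantly on the coloring, its expectation is a $\Lambda$-invariant positive element of $M$ with finite nonzero trace.
\end{proof}

\section{Rigidity of couplings}\label{sec.rigidity}

We keep the notation of Section \ref{sec.groups}. The following is our main technical result.

\begin{theorem}\label{thm.rigidity}
Let $L$ and $L'$ be labelings.
\begin{enumerate}
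\item If $W_L$ and $W_{L'}$ admit a coupling, then $L'=\gamma\cdot L$ for some $\gamma\in\Gamma$.
\item If $\Lambda=G$, then $W_L$ is taut.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $M$ be a coupling of $W=W_L$ and $W'=W_{L'}$. Subgroups of $W'$ carry a prime.

{\bf Step 1.} We prove that $z(N,N')=1=z(N',N)$. The use of \cite{PV12} to locate the base is as in \cite{CIOS21}.

By symmetry, it suffices to prove the first equality. Assume that $1-z(N,N')\neq0$. This projection is $(W\times W')$-invariant. Lemma \ref{lem.picture} gives a representation $\pi_0$ of $W$ in a corner of $P_1=P\ovt L(W')$ with $\pi_0(N)''\not\prec P\ovt L(N')$. Define
$$\Delta:P_1\to P_1\ovt L(\Gamma):\Delta(a\ot\lambda_h)=a\ot\lambda_h\ot\lambda_{\bar h}\qquad\text{and}\qquad\pi=\Delta\circ\pi_0\;.$$
By Popa's criterion \cite[Corollary 2.3]{Pop03}, there are unitaries in $\pi_0(N)''$ whose components along each coset of $N'$ tend to zero in $\|\cdot\|_2$. Their images under $\Delta$ show that $\pi(N)''\not\prec P_1\ot1$. A fortiori, $\pi(W)''\not\prec P_1\ot1$. In this step, ``amenable'' means amenable relative to $P_1\ot1$. By Proposition \ref{prop.known}(ii), $\pi(W)''$ is not amenable. Since $W$ normalizes $N$, Proposition \ref{prop.known}(iii) implies that $\pi(N)''$ is not amenable.

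For finite $S\subset E$, let $q_S$ be the complement in $\pi(1)$ of the largest projection on which $\pi(N_S)''$ is amenable. Then $q_S$ commutes with $\pi(N)$, and $\pi(g)q_S\pi(g)^*=q_{\bar gS}$ for $g\in W$. If $q_S\neq0$, then $\pi(N_S)''q_S\not\prec P_1\ot1$, so that its relative commutant is amenable. When $S'\cap S=\emptyset$, this commutant contains $\pi(N_{S'})''q_S$, and thus $q_Sq_{S'}=0$.

The set $S$ has infinitely many pairwise disjoint translates under $W/N$. The corresponding projections are orthogonal and have the same trace, so $q_S=0$. Since $N$ is the increasing union of the $N_S$, we find that $\pi(N)''$ is amenable. This is a contradiction.

By Lemma \ref{lem.z}(ii), Step 1 also gives
\begin{equation}\label{eq.no-small}
z(N,\Sigma)=0\quad\text{for every infinite index subgroup $\Sigma<N'$.}
\end{equation}

{\bf Step 2.} We prove that $\bigvee_{d\in E}z(N^e,N'^d)=1$ for every $e\in E$.

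All the projections $z(N^e,N'^d)$ and $z(N'^d,N^e)$ belong to the center $\mathcal Z$ of $M^{N\times N'}$. Assume that the join is not $1$. By Step 1, its complement dominates a nonzero projection $f_0\in M^{N\times N'}$ with $\Tr_{N'}(f_0)<\infty$. Lemma \ref{lem.picture} provides $f\leq f_0$, an isomorphism $\Phi$ and a representation $\pi$ of $N$ in $p(P\ovt L(N'))p$ such that
$$\pi(N^e)''\not\prec P\ovt L(N'^d)\quad\text{for all $d\in E$.}$$

Put $Q=\pi(R_e)''$ and fix $d\in E$. Let $\Sigma_1,\Sigma_2<N'$ be the preimages of the two free factors of $D'_d$. They have infinite index, and $N'=\Sigma_1\ast_{N'^d}\Sigma_2$. Let $q$ be the complement in $p$ of the largest projection on which $Q$ is amenable relative to $P\ovt L(N'^d)$. It commutes with $\pi(N)$.

Assume that $q\neq0$, and apply Proposition \ref{prop.known}(iv) to $Qq$. The first alternative fails because $\pi(N^e)q$ commutes with $Qq$. The second fails by \eqref{eq.no-small}, because $\pi(N)q$ normalizes $Qq$. The third fails by the definition of $q$. So $q=0$.

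Thus $Q$ is amenable relative to $P\ovt L(N'^d)$ for every $d$. By Proposition \ref{prop.known}(v), it is amenable relative to $P\ovt L(\bigcap_{d\in S}N'^d)$ for every finite $S\subset E$. The normal subgroup $\bigcap_{d\in S}N'^d$ intersects $N'_S$ trivially, so $\ell^2(N')$ is coarse as a bimodule over these two groups. By Proposition \ref{prop.known}(vi), $Q$ is amenable relative to $P\ot1$. Via $\Phi$, we get an $R_e$-invariant state on $fMf$, and hence on $M$. Since $R_e$ acts properly and is nonamenable, this is absurd.

{\bf Step 3.} We construct a partition of unity $(c_\gamma)_{\gamma\in\Gamma}$ in $\mathcal Z$ such that
\begin{equation}\label{eq.c}
\si_{(g,h)}(c_\gamma)=c_{\bar h\gamma\bar g^{-1}}\quad\text{for all $g\in W$, $h\in W'$.}
\end{equation}

By Lemma \ref{lem.z}(ii) and Proposition \ref{prop.groups}(i),
\begin{equation}\label{eq.orth}
z(N^e,N'^d)\,z(N'^d,N^{e_1})=0\quad\text{whenever $e_1\neq e$.}
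\end{equation}
By Step 2 with the two groups exchanged, $\bigvee_{e_1}z(N'^d,N^{e_1})=1$. So $z(N^e,N'^d)\leq z(N'^d,N^e)$. By symmetry, both projections are equal, and we denote them by $z_{e,d}$. By Step 2, \eqref{eq.orth} and their symmetric versions, every row and every column of $(z_{e,d})$ is a partition of unity. Writing $\mathcal Z=L^\infty(\Omega)$, almost every $\om\in\Omega$ thus defines a bijection $\varphi_\om$ of $E$ by $z_{e,\varphi_\om(e)}(\om)=1$.

Let $S\subset E$ be a finite nonempty set of edges without a common vertex, so that $N=\prod_{e\in S}N^e$. Let $\varphi:S\to E$ be a map with $\prod_{e\in S}z_{e,\varphi(e)}\neq0$, and put $\Sigma=\prod_{e\in S}N'^{\varphi(e)}$. By Lemma \ref{lem.z}(i) and (iii),
$$0\neq\prod_{e\in S}z_{e,\varphi(e)}\leq\prod_{e\in S}z(N^e,\Sigma)\leq z(N,\Sigma)\;.$$
By \eqref{eq.no-small} and Proposition \ref{prop.groups}(iii), the edges of $\varphi(S)$ have no common vertex.

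By symmetry, for a.e.\ $\om$, a finite set of edges has a common vertex if and only if its image under $\varphi_\om$ does. The maximal sets with a common vertex are the sets of all edges at one vertex. So $\varphi_\om$ permutes these sets and is induced by a graph automorphism. By our choice of the graph, $\varphi_\om$ is the translation by a unique element of $\Gamma$. The projections $c_\gamma=\bigwedge_{e\in E}z_{e,\gamma e}$ therefore sum to $1$. They satisfy \eqref{eq.c} because $\si_{(g,h)}(z_{e,d})=z_{\bar ge,\bar hd}$.

{\bf Step 4.} Choose $\gamma$ with $c_\gamma\neq0$. Conjugation by $t_\gamma$ gives an isomorphism $W_{\gamma^{-1}\cdot L'}\to W_{L'}$ that translates the edges by $\gamma$. Composing $v$ with it, we replace $L'$ by $\gamma^{-1}\cdot L'$ and may assume that $c_1\neq0$. When $\Lambda=G$, no replacement is needed, because all $c_\gamma$ are translates of $c_1$.

Both $W$ and $W'$ are quotients of $\Lambda$, and we let $g\in\Lambda$ act on $M$ by $\si_{(g,g)}$. We prove that $M$ contains a nonzero $\Lambda$-invariant projection of finite trace.

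By \eqref{eq.c}, $c_1$ is $\Lambda$-invariant and its translates under $W'/N'$ are orthogonal. So $\Tr_{N'}(c_1)\leq\Tr_{W'}(1)<\infty$, and $M^{N'}$ has a $\Lambda$-invariant normal state. We now apply Proposition \ref{prop.lifting} twice, using Proposition \ref{prop.groups}(ii). First take $C=N'/R'=\bigoplus_{s\in\Gamma}A'_s$ acting on $M^{R'}$. Then take $C=R'=\bigoplus_{e\in E}R'_e$ acting on $M$. In both cases, $\Lambda$ has infinite orbits on the index set. We get a $\Lambda$-invariant normal state on $M$, and take a spectral projection of its density.

{\bf End of the proof.} Let $q\neq0$ be the join of all $\Lambda$-invariant projections of finite trace. For two such projections $f$ and $f'$, the function $h\mapsto\Tr(f\si_{(1,h)}(f'))$ on $W'$ is conjugation invariant and vanishes at infinity. Since $W'$ is icc, it is zero for $h\neq1$. So $\si_{(1,h)}(q)\perp q$ for all $h\in W'\setminus\{1\}$. In the same way, $\si_{(g,1)}(q)\perp q$ for all $g\in W\setminus\{1\}$.

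Since $\si_{(g,g)}(q)=q$, an element $g\in\Lambda$ is trivial in $W$ if and only if it is trivial in $W'$. So $K^L=K^{L'}$, and (i) follows from Proposition \ref{prop.groups}(v).

Finally, let $\Lambda=G$ and $L=L'$. The projection $r=1-\sum_{g\in W}\si_{(g,1)}(q)$ is $(W\times W)$-invariant. If $r\neq0$, Step 4 applies to the coupling $rMr$ and gives a nonzero $\Lambda$-invariant projection of finite trace that is orthogonal to $q$. This is absurd. So $r=0$ and (ii) is proven.
\end{proof}

We can now prove Theorem \ref{thm.C}. By \cite{DJK94}, every countable Borel equivalence relation is Borel reducible to the orbit relation of the shift $\F_2\curvearrowright\{0,1\}^{\F_2}$. So it suffices to prove the following.

\begin{theorem}\label{thm.Borel}
There is a continuous map $x\mapsto W_x$ from $\{0,1\}^{\F_2}$ to the space of marked, torsion free, icc groups with property~(T) such that $W_x\cong W_y$ if $x$ and $y$ lie in the same orbit, while $L(W_x)$ and $L(W_y)$ are not W$^*$-correlated otherwise.
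\end{theorem}
\begin{proof}
By \cite[Theorem 1.1]{OW07}, we can choose $G$ and $\Lambda$ with $G/\Lambda\cong\F_2$. The labelings with values in the two subgroups $\{1\}$ and $[F,F]$ form a copy of $\{0,1\}^{\F_2}$, on which $\Gamma$ acts through the shift. Mark each $W_L$ by a fixed finite generating set of $\Lambda$. Whether a given element of $\Lambda$ belongs to $K^L$ depends on only finitely many $L_s$, so $L\mapsto W_L$ is continuous. Now apply Proposition \ref{prop.groups}, Lemma \ref{lem.coupling} and Theorem \ref{thm.rigidity}(i).
\end{proof}

\section{Von Neumann equivalence superrigidity}\label{sec.superrigid}

In \cite{Fur99}, Furman deduced measure equivalence rigidity from a description of the self-couplings. We adapt his method. The new point is that the relevant projections do not commute a priori. Their commutation comes from the following observation.

\begin{lemma}\label{lem.icc}
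Let $\si$ be a trace preserving action of an icc group $W$ on $(\cM,\Tr)$. Let $(q_k)_{k\in W}$ be a partition of unity with $\si_g(q_k)=q_{gkg^{-1}}$. Every invariant vector $\xi\in L^2(\cM)$ satisfies $\xi=q_1\xi=\xi q_1$.
\end{lemma}
\begin{proof}
The functions $k\mapsto\|q_k\xi\|_2^2$ and $k\mapsto\|\xi q_k\|_2^2$ are summable and conjugation invariant.
\end{proof}

\begin{proposition}\label{prop.Furman}
Let $W$ be taut and let $M$ be a coupling of $W$ and $H$. There are a projection $f\in M$ and a homomorphism $\delta:H\to W$ with finite kernel and finite index image such that
$$\Tr_W(1)=\Tr(f)\qquad\text{and}\qquad\Tr_H(1)=\frac{[W:\delta(H)]}{|\ker\delta|}\,\Tr(f)\;.$$
\end{proposition}
\begin{proof}
Let $y$ and $y'$ be cutoffs of finite trace for $W$, resp.\ $H$. For $n=2,3$, the diagonal action of $H$ on $M^{\ovt n}$ is proper. Denote its fixed point algebra by $M_n$, with trace $\Tr_H$. The group $W^n$ acts on $M_n$ by inner automorphisms.

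The element $\sum_{h\in H}\si_h(y\ot y')$ of $M_2$ is a cutoff for $W\times1$, with trace $\Tr(y)\Tr(y')$. By symmetry, $M_2$ is a coupling of $W$ with itself. Take the projection $q\in M_2$ given by tautness, with its translates $(q_k)_{k\in W}$. Applying Lemma \ref{lem.icc} to the flip of $q$, we see that $q$ is flip invariant.

Using leg numbering, put $\xi=q_{12}q_{23}\in M_3$. We have
$$\sum_{g,k\in W}\si_{(g,1,k)}(\xi\xi^*)=\sum_{g,k\in W}(q_g)_{12}\,(q_{k^{-1}})_{23}\,(q_g)_{12}=1\;.$$
So $\xi\xi^*$ is a cutoff for $W\times1\times W$. The element $\sum_h\si_h(y\ot y'\ot y)$ is another one, and it has finite trace. Hence $\xi\in L^2(M_3)$. Since $\xi$ is invariant under the diagonal action of $W$, Lemma \ref{lem.icc} gives $\xi=\xi q_{12}$ and $\xi=q_{13}\xi$. The first equality says that $q_{12}$ and $q_{23}$ commute. The second says that
\begin{equation}\label{eq.transitive}
q_{12}\,q_{23}\leq q_{13}\;.
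\end{equation}

By flip invariance, $q_{12}$ also commutes with $q_{13}$. So the slices $(\mathrm{id}\ot\om)(q)$, $\om\in M_*$, generate an abelian von Neumann algebra $\cA\subset M$, and $q\in\cA\ovt\cA$. Since $q$ is invariant under the diagonal actions of $W$ and $H$, the algebra $\cA$ is globally $(W\times H)$-invariant.

Write $\cA=L^\infty(Y)$ and define $\Psi:Y\times Y\to W$ by $\Psi=k$ on the support of $q_k$. Then $\Psi(gx,g'x')=g\Psi(x,x')g'^{-1}$. Translating \eqref{eq.transitive} by $W^3$, we get $\Psi(x,x')\Psi(x',x'')=\Psi(x,x'')$ a.e. For a generic $x_0\in Y$, the map $\psi=\Psi(\,\cdot\,,x_0)$ is therefore $W$-equivariant and satisfies $\Psi(x,x')=\psi(x)\psi(x')^{-1}$ a.e. The indicator functions $f_k$ of the sets $\psi^{-1}(k)$ thus satisfy
$$\si_g(f_k)=f_{gk}\qquad\text{and}\qquad q=\sum_{k\in W}f_k\ot f_k\;.$$
It follows that $\cA\cong\ell^\infty(W)$, with minimal projections $f_k$. The action of $H$ on $\cA$ commutes with the left translations. So $\si_h(f_k)=f_{k\delta(h)^{-1}}$ for a homomorphism $\delta:H\to W$.

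The projection $f=f_1$ is a cutoff for $W$, so $\Tr(f)=\Tr_W(1)<\infty$. It is fixed by $\ker\delta$. Since the coefficients of $H$ on $L^2(M)$ vanish at infinity, $\ker\delta$ is finite. By \eqref{eq.sum}, each of the projections $\sum_{l\in k\delta(H)}f_l$ has $\Tr_H$ equal to $\Tr(f)/|\ker\delta|$. Summing over the cosets gives the formula for $\Tr_H(1)$. In particular, $\delta(H)$ has finite index.
\end{proof}

\begin{theorem}\label{thm.superrigid}
Every taut group $W$ satisfies the equivalence of (i)--(iv) in Theorem \ref{thm.A}, and $L(H)\cong L(W)^t$ implies that $t=1$ and $H\cong W$.

Every countable group $C$ embeds into continuum many taut property~(T) groups that are pairwise not von Neumann equivalent, and torsion free if $C$ is.
\end{theorem}
\begin{proof}
The implications (iv) $\Rightarrow$ (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) hold for all groups. The implication (i) $\Rightarrow$ (iv) follows from Lemma \ref{lem.coupling} and Proposition \ref{prop.Furman}.

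An isomorphism $L(H)\cong L(W)^t$ gives an $L(W)$-$L(H)$-bimodule $\cH$ whose two dimensions are $t$ and $1/t$. These are the numbers $\Tr_W(1)$ and $\Tr_H(1)$ of the coupling $M=B(\cH)$. Since $H$ is icc, the homomorphism $\delta$ of Proposition \ref{prop.Furman} is injective. So $[W:\delta(H)]\Tr(f)^2=1$. As $\Tr(f)$ is a positive integer, $\delta$ is surjective and $t=1$.

For the second part, take $\Lambda=G$. There are continuum many isomorphism classes of finitely generated, infinite, torsion free groups $C'$. By the Higman-Neumann-Neumann theorem, each $C\times C'$ embeds into a $2$-generated group, which is torsion free if $C$ is. A countable group has only countably many finitely generated subgroups. So there are continuum many $L\lhd F$ such that $F/L$ is infinite, contains $C$, and is torsion free if $C$ is. By Proposition \ref{prop.groups} and Theorem \ref{thm.rigidity}, the groups $W_L$ have the required properties.
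\end{proof}

\begin{remark}\label{rem.no-finite-quotients}
If $G=\Lambda$ has no proper subgroup of finite index, neither has $W=W_L$. Then every icc group that is von Neumann equivalent to $W$ is isomorphic to $W$, and the II$_1$ factors in Theorem \ref{thm.B} are just the $L_\om(W)^t$.

Such a $G$ exists by the recent preprints \cite{OAI26c,LM26}, on which no other result of this paper depends. They provide a torsion free hyperbolic group $G_1$ whose finite residual $R_1$ is nontrivial, and hence nonelementary. Let $G_2$ be an infinite torsion free hyperbolic group with property~(T). By \cite[Theorem 2]{Ols93}, $G_1\ast G_2$ has a torsion free nonelementary hyperbolic quotient $G$ onto which both $R_1$ and $G_2$ surject. This group has property~(T) and no nontrivial finite quotient.
\end{remark}

\section{\boldmath The W$^*$-correlation class of a taut group}\label{sec.class}

We finally prove Theorem \ref{thm.B}. Given a W$^*$-correlation between $L(W)$ and $B$, tautness provides a $W$-grading on the $L^2$-space of an amplification of $B$. We show that the component of degree $1$ comes from an atomic subalgebra.

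\begin{theorem}\label{thm.class}
Let $W$ be taut and let $B$ be a finite von Neumann algebra with separable predual. Then $B$ is W$^*$-correlated to $L(W)$ if and only if $B$ is a finite or countable direct sum of factors $L_\om(W_0)^t$, with $W_0<W$ of finite index, $\om\in Z^2(W_0,\T)$ and $t>0$.
\end{theorem}
\begin{proof}
The bimodule $\ell^2(W)$ shows that $L(W_0)$ is W$^*$-correlated to $L(W)$. So all such direct sums are W$^*$-correlated to $L(W)$, by \cite[Example 4.3 and Proposition 4.4]{DV25}.

Conversely, take a W$^*$-correlation. After passing to matrices over $P$, it is of the form $\cH=pL^2(P\ovt B)$, with a representation $u:W\to\cU(p(P\ovt B)p)$. Fix a tracial state on $B$ and define the semifinite algebras
$$\widehat\cB=B(L^2(P))\ovt B\qquad\text{and}\qquad\cB=p\widehat\cB p\;.$$
Since $B$ acts faithfully on $\cH$, the projection $p$ has central support $1$ in $\widehat\cB$. We identify
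$$L^2(\widehat\cB)=\HS\ot L^2(B)=L^2(P)\ot L^2(B)\ot\overline{L^2(P)}\;,$$
where $\HS$ is the space of Hilbert-Schmidt operators on $L^2(P)$.

The right action of $P$ gives a copy $P\op\subset\widehat\cB$, with relative commutant $P\ovt B$. Left and right multiplication by $P\op$ define a normal action of $Q=P\op\ovt P$ on $L^2(\widehat\cB)$. Its commutant is $\widehat M=P\ovt B(L^2(B))\ovt P\op$, with trace $\tau\ot\Tr\ot\tau$. Let $M$ be the corner of $\widehat M$ given by the submodule $L^2(\cB)$.

The group $W$ acts on $L^2(\cB)$ by left multiplication with $u_g$ and by right multiplication with $u_g^*$. For the first action, the inclusion $L^2(\cB)\subset\cH\ot\overline{L^2(P)}$ shows that $L^2(\cB)$ embeds into a finite multiple of $L^2(Q)\ot\ell^2(W)$. Taking adjoints, the same holds for the second action. By Lemma \ref{lem.coupling}, $M$ is a coupling of $W$ with itself.

Take $q\in M$ as given by tautness, with its translates $q_k$, and put $\cK=qL^2(\cB)$. Then $\Tr(q)<\infty$, the space $\cK$ is a $Q$-submodule, and
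\begin{equation}\label{eq.grading}
u_g\cK u_g^*=\cK\quad\text{for all $g\in W$,}\qquad L^2(\cB)=\bigoplus_{g\in W}u_g\cK\;.
\end{equation}

{\bf Step 1.} We give an intrinsic description of $\cK$.

Let $V$ range over the finite dimensional self-adjoint subspaces of $B$. Let $r_V\in\widehat M$ be the projection onto $\HS\ot V$, so that $\Tr(r_V)=\dim V$. For $\xi\in L^2(\cB)$, write $\xi_g=u_g\xi u_g^*$. Call $\xi$ \emph{tight} if
$$\inf_V\,\sup_{g\in W}\|\xi_g-r_V\xi_g\|_2=0\;.$$
The tight vectors form a closed self-adjoint $Q$-submodule. We claim that it equals $\cK$.

The $Q$-bounded vectors are dense in every $Q$-submodule, so it suffices to consider a $Q$-bounded $\xi$. All $\xi_g$ then have the same bound $\kappa$. Hence $\|T\xi_g\|_2\leq\kappa\|T\|_{2,\Tr}$ for all $T\in\widehat M$ and $g\in W$.

If $\xi\in\cK$, then $\|\xi_g-r_V\xi_g\|_2\leq\kappa\|(1-r_V)q\|_{2,\Tr}$, which tends to zero as $V$ grows. So $\xi$ is tight. Conversely, let $\xi$ be tight and $k\neq1$. For all $g$ and $V$,
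$$\|q_k\xi\|_2=\|q_{gkg^{-1}}\xi_g\|_2\leq\|\xi_g-r_V\xi_g\|_2+\kappa\|q_{gkg^{-1}}r_V\|_{2,\Tr}\;.$$
We have $\sum_l\|q_lr_V\|_{2,\Tr}^2\leq\dim V$, and $k$ has an infinite conjugacy class. So for fixed $V$, the last term can be made arbitrarily small by the choice of $g$. Tightness then gives $q_k\xi=0$. So $\xi\in\cK$.

{\bf Step 2.} We prove that $\cK\cap\cB$ is a $*$-algebra that is dense in $\cK$.

The operator norm is dominated by the Hilbert-Schmidt norm. So there are constants $\kappa_V$ such that $r_V\eta\in\widehat\cB$ and $\|r_V\eta\|\leq\kappa_V\|\eta\|_2$ for all $\eta\in L^2(\widehat\cB)$. For $\xi,\eta\in\cK\cap\cB$, we get
$$\|\xi_g\eta_g-(r_V\xi_g)(r_{V'}\eta_g)\|_2\leq\|\xi_g-r_V\xi_g\|_2\,\|\eta\|+\kappa_V\|\xi\|_2\,\|\eta_g-r_{V'}\eta_g\|_2\;.$$
Choosing first $V$ and then $V'$, the right side is uniformly small. Since $(r_V\xi_g)(r_{V'}\eta_g)$ belongs to $\HS\ot\operatorname{span}(VV')$, the product $\xi\eta$ is tight.

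Next let $\xi\in\cK$ be self-adjoint and put $\varphi(t)=\max(-n,\min(t,n))$. Fix $\eps>0$ and take $V$ with $\|\xi_g-r_V\xi_g\|_2<\eps$ for all $g$. The function $\varphi(t)/t$ is continuous. So there is a polynomial $\psi$ with $|\varphi(t)-\psi(t)|\leq\eps|t|$ for $|t|\leq\kappa_V\|\xi\|_2$. Since $\varphi$ is $1$-Lipschitz, it is also $1$-Lipschitz for $\|\cdot\|_2$ on self-adjoint elements. Therefore,
$$\|\varphi(\xi_g)-\psi(r_V\xi_g)\|_2\leq\eps+\eps\|\xi\|_2\quad\text{for all $g\in W$.}$$
As $\psi(0)=0$, all the elements $\psi(r_V\xi_g)$ lie in $\HS\ot V'$ for one finite dimensional $V'$. So $\varphi(\xi)$ is tight. Letting $n\to\infty$, Step 2 is proven.

Let $\cB_0$ be the weak closure of $\cK\cap\cB$. It is normalized by $u(W)$. By \eqref{eq.grading}, its unit acts as the identity on $L^2(\cB)$, and thus equals $p$. The trace is semifinite on $\cB_0$, and $L^2(\cB_0)=\cK$. Since $\cK\cap\cB$ is a $P\op$-bimodule, $P\op p\subset\cB_0$.

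{\bf Step 3.} We prove that $\cB_0$ is a direct sum of type I factors.

Choose an orthonormal basis $(c_i)$ of $L^2(P)$ inside $P$, and an orthonormal basis $(b_k)$ of $L^2(B)$. Let $a_n$ be the projection onto $\operatorname{span}\{c_1,\ldots,c_n\}$, and define the projection $T_n$ on $L^2(\widehat\cB)$ by $T_n(x)=(a_n\ot1)x(a_n\ot1)$. Since $q$ commutes with $Q$,
$$\sum_{i,j\leq n}\sum_k\|q(c_i\ot b_k\ot\overline{c_j})\|_2^2\leq\sum_{i,j\leq n}\|c_i\|^2\|c_j\|^2\,\Tr(q)<\infty\;.$$
So $qT_n$ is Hilbert-Schmidt, and $T_n$ is compact on $\cK$.

Let $s\in\cB_0$ be a projection of finite trace. For $x$ in the unit ball of $s\cB_0s$, we have $\|x-T_n(x)\|_2\leq2\|s-(a_n\ot1)s\|_2$, which tends to zero. This unit ball is thus $\|\cdot\|_2$-precompact. So $s\cB_0s$ has no diffuse direct summand, and Step 3 follows.

{\bf End of the proof.} Let $s$ be a minimal projection of $\cB_0$, with central support $c$ in $\cB_0$. Since $c$ commutes with $P\op$, it belongs to the finite algebra $p(P\ovt B)p$. Its conjugates $u_gcu_g^*$ are pairwise equal or orthogonal. So the stabilizer $W_0<W$ of $c$ has finite index.

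For $g\notin W_0$, we have $s\cB_0u_gs=\{0\}$. For $g\in W_0$, the minimal projections $s$ and $u_gsu_g^*$ are equivalent in $\cB_0$. So $s\cB_0u_gs$ is spanned by a single unitary $w_g$ of $s\cB s$. Then $w_gw_h=\om(g,h)w_{gh}$ for some $\om\in Z^2(W_0,\T)$. By \eqref{eq.grading}, the $w_g$ form an orthogonal basis of $L^2(s\cB s)$. Hence $s\cB s\cong L_\om(W_0)$, which is a II$_1$ factor because $W_0$ is icc.

The central supports in $\widehat\cB$ of these projections $s$ are therefore minimal central projections, and their join is $1$. Since $\widehat\cB=B(L^2(P))\ovt B$, the algebra $B$ is a direct sum of factors, each of which is stably isomorphic to some $L_\om(W_0)$.
\end{proof}

\end{document}
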